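# Prime twists of elliptic curves and Silverman's conjecture

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $E$ be any elliptic curve over any number field. Consider the quadratic twists of $E$ that have prescribed behaviour at finitely many places and are ramified at exactly one further prime. We prove that at least $1/50$ of them have $2^\infty$-Selmer corank at most one. Over $\mathbb Q$ it follows unconditionally that, for every $E$, the twist by $p$ or $-p$ has rank zero for at least $1\%$ of all primes $p$. This proves the rank zero part of Silverman's conjecture. The positive rank part follows on combining our theorem with the recently announced $2$-converse theorem.

## 1. Introduction

For an elliptic curve $E$ over a number field $K$, let $r(E)$ be the $\mathbb Z_2$-corank of $\mathrm{Sel}_{2^\infty}(E/K)$. Then $\operatorname{rank}E(K)\le r(E)$, with equality if and only if $\text{Ш}(E/K)[2^\infty]$ is finite. We write $E^d$ or $E^\chi$ for a quadratic twist.

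**Conjecture** (Silverman; see [On, p. 350], [OS, p. 653], [KL2, Conjecture 1.1]). *Let $E/\mathbb Q$ be an elliptic curve. For a positive proportion of primes $p$, the curve $E^p$ or $E^{-p}$ has rank zero. For a positive proportion of primes $p$, the curve $E^p$ or $E^{-p}$ has positive rank.*

### 1.1. Previous results

Ono and Skinner [OS] verified the rank zero part for curves of conductor at most $100$. Further results on prime twists are due to Ono [On], Mazur–Rubin [MR], Coates–Li–Tian–Zhai [CLTZ], Kriz–Li [KL1, KL2], Barrera Salazar–Pacetti–Tornaría [BPT] and Chida–Wakatsuki [CW]. These results need a hypothesis on $E$, such as a small $2$-Selmer group or the indivisibility of an $L$-value or of a Heegner point.

For arbitrary $E/\mathbb Q$, Hoffstein and Luo [HL] found rank zero twists by integers with a bounded number of prime factors. Smith [Sm2, Sm3] proved that $r(E^d)\le1$ for $100\%$ of integers $d$. His method uses integers with many prime factors and gives no information about primes. To our knowledge, it was not known that every curve has even one prime twist of rank zero.

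A theorem of Yoo and Yu [YY] shows why $2$-descent is not enough. Suppose that $E(K)[2]=0$, and let $L$ be the cubic field generated by a point of order $2$. If $E$ is *nice* in their sense at every finite prime, then
$$n\le \dim \mathrm{Sel}_2(E/K)\le n+[K:\mathbb Q],\qquad n=\dim C_L^\infty[2]-\dim C_K^+[2]. \tag{1.1}$$
Here $C_L^\infty$ is the semi-narrow class group and $C_K^+$ is the narrow class group. Twisting does not change $L$, and changing the local condition at one odd prime lowers the $2$-Selmer rank by at most $2$. So a large class group cannot be removed from the Selmer group by a prime twist. We show that a single prime can instead move the Selmer classes into the Tate–Shafarevich group.

### 1.2. New results

Let $E$ be an elliptic curve over a number field $K$. Let $\Sigma$ be a finite set of places containing the archimedean places, the places above $2$ and the places of bad reduction. Assume that the ring $\mathcal O_\Sigma$ of $\Sigma$-integers has odd class number. Every finite set of places is contained in such a $\Sigma$. For each $v\in\Sigma$ choose any quadratic character $\chi_v$ of $G_{K_v}$, possibly trivial.

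Let $\mathcal P$ be the set of primes $\mathfrak p\notin\Sigma$ for which there is a quadratic character $\chi_{\mathfrak p}$ of $G_K$ that restricts to $\chi_v$ for all $v\in\Sigma$ and, outside $\Sigma$, is ramified exactly at $\mathfrak p$. By Lemma 2.1, $\chi_{\mathfrak p}$ is unique and $\mathcal P$ has positive density. Put $E_{\mathfrak p}=E^{\chi_{\mathfrak p}}$. Proportions of primes always refer to lower natural density, with primes ordered by norm.

**Theorem A.** *For every $K$, $E$, $\Sigma$ and $(\chi_v)$ as above, at least $1/50$ of the primes $\mathfrak p\in\mathcal P$ satisfy $r(E_{\mathfrak p})\le 1$. If $E(K)[2]=0$, the proportion is at least $1/6$.*

There is no hypothesis on torsion, isogenies, reduction, complex multiplication or the Selmer group of $E$.

To pass from corank one to rational points we use the following statement.

> **$2$-converse theorem** [OA]. If $E/\mathbb Q$ has $r(E)\in\{0,1\}$, then its analytic rank and its Mordell–Weil rank both equal $r(E)$, and $\text{Ш}(E/\mathbb Q)$ is finite.

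This is the main result of a 2026 preprint. Burungale and Tian [BT] give a separate proof when $r(E)=0$ and $\mathbb Q(E[2])/\mathbb Q$ is abelian. We use it only in part (3) of the next corollary. Write $p^*=(-1)^{(p-1)/2}p$.

**Corollary B.** *Let $E/\mathbb Q$ be any elliptic curve, of conductor $N_E$.*

1. *At least $1/100$ of all primes satisfy $r(E^{p^*})=0$, and at least $1/100$ satisfy $r(E^{p^*})=1$. In particular, the rank zero part of Silverman's conjecture holds for $E$.*
2. *Fix a sign $\pm$, a positive multiple $M$ of $2N_E$ and a prime $p_0\nmid M$. Among the primes $p$ such that $pp_0$ is a square in $\mathbb Q_q$ for every prime $q\mid M$, at least $1/50$ satisfy $r(E^{\pm p})\le1$.*
3. *Given the $2$-converse theorem, (1) and (2) hold with $r$ replaced by the analytic rank or by the Mordell–Weil rank. In particular, $L(E^{p^*},1)\neq0$ for at least $1\%$ of all primes, and both parts of Silverman's conjecture hold.*

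For the positive rank part, finiteness of the groups $\text{Ш}(E^{p^*})[2^\infty]$ would also suffice. Part (2) allows one to impose, for example, the Heegner hypothesis on $\mathbb Q(\sqrt{-p})$.

Over general number fields, the methods of [MR] and [Sm2, Sm3] produce rank zero twists only under hypotheses on $E$ or $K$. For instance, [Sm3] leaves aside curves whose complex multiplication is defined over $K$. We show that parity is the only obstruction to a twist with finite Selmer group.

**Corollary C.** *Let $E$ be an elliptic curve over a number field $K$. If some quadratic twist of $E$ has even $2^\infty$-Selmer corank, then infinitely many quadratic twists have finite $2^\infty$-Selmer group, and hence rank zero.*

Finally, we return to the setting of (1.1).

**Corollary D.** *Suppose that $E(K)[2]=0$ and that all $\chi_v$ are trivial. Let $s=\dim\mathrm{Sel}_2(E/K)$, and let $j\in\{0,1\}$ be its parity. For at least $1/3$ of the primes $\mathfrak p\in\mathcal P$ that are inert in $L$,*
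$$\mathrm{Sel}_{2^\infty}(E_{\mathfrak p}/K)\cong(\mathbb Q_2/\mathbb Z_2)^j\oplus(\mathbb Z/2)^{s-j}.$$
*In particular, if $E$ is nice at all finite primes and $s$ is even, these twists have rank zero and $\text{Ш}[2^\infty]\cong(\mathbb Z/2)^s$ with $n\le s\le n+[K:\mathbb Q]$.*

One expects the proportion in Theorem A to be $1$. We do not prove this, and we have not optimized the constants.

### 1.3. Method

The Cassels–Tate pairing of $E_{\mathfrak p}$, on classes unramified at $\mathfrak p$, is governed by a Frobenius element in a fixed number field. This idea is due to Smith [Sm1] for full rational $2$-torsion and to Morgan [Mor] for Frobenius elements with no fixed point on $E[2]$; see also Harpaz [Ha]. In §3 we prove the formula in the generality we need. It shows that multiplying Frobenius by a suitable square changes the pairing by an explicit form of rank at most two.

If $E$ has a $2$-isogeny, the pairing is constant on a subspace, and this can force a large radical for every $\mathfrak p$. Two new ingredients overcome this. In §4 we show that an inequality on the isotropic subspaces of the constant part makes the radical minimal with probability bounded below by an absolute constant. In §5 we show that some curve isogenous to $E$ satisfies the inequality we need. This step was prompted by Smith's use of isogenies in [Sm3], which concerns the divisible part of the Selmer group.

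## 2. Preliminaries

Write $G=G_K$ and $V=E[2]$. We identify $\mathbb F_2$ with $\mu_2$ and with $\frac12\mathbb Z/\mathbb Z$. Quadratic characters and the Weil pairing $e:V\times V\to\mathbb F_2$ are written additively. We identify $E^\chi(\bar K)$ with $E(\bar K)$, with the Galois action multiplied by $(-1)^\chi$. Thus $E^\chi[2]=V$. Dimensions are over $\mathbb F_2$.

Let $W$ be a subspace of a space with an alternating form. We write $\operatorname{rad}W$ for the radical of the restricted form, and $i(W)$ for the largest dimension of a totally isotropic subspace of $W$. Then
$$2\,i(W)=\dim W+\dim\operatorname{rad}W. \tag{2.1}$$

Let $K_1$ be the maximal elementary abelian $2$-extension of $K$ unramified outside $\Sigma$. By our assumptions on $\Sigma$, it is generated by the square roots of the elements of $\mathcal O_\Sigma^\times$.

**Lemma 2.1.** *There is $g_0\in\mathrm{Gal}(K_1/K)$ such that $\mathcal P$ is the set of primes outside $\Sigma$ with Frobenius $g_0$. For $\mathfrak p\in\mathcal P$, the character $\chi_{\mathfrak p}$ is unique.*

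*Proof.* Put $J=\prod_{v\in\Sigma}K_v^\times\times\prod_{v\notin\Sigma}\mathcal O_v^\times$. Then $J/\mathcal O_\Sigma^\times$ has odd index in the idele class group. So quadratic characters of $G$ correspond bijectively to quadratic characters of $J$ that are trivial on $\mathcal O_\Sigma^\times$.

The conditions on $\chi_{\mathfrak p}$ determine its restriction to $J$. This restriction is trivial on $\mathcal O_\Sigma^\times$ if and only if the quadratic residue symbol of each $u\in\mathcal O_\Sigma^\times$ at $\mathfrak p$ equals $\sum_{v\in\Sigma}\chi_v(u)$. That condition prescribes the Frobenius of $\mathfrak p$ in $K_1$. ∎

For any elliptic curve, the group $A=\mathrm{Sel}_{2^\infty}$ carries the Cassels–Tate pairing. It is alternating, and its kernel is the divisible part $A_{\rm div}$ [Ca]. An isogeny and its dual are adjoint for it [Mi, I.6.10].

**Lemma 2.2.** *Let $\varphi:E\to E'$ be an isogeny over $K$, and let $A,A'$ be the $2^\infty$-Selmer groups. The orthogonal complement of $A[\varphi]$ in $A$ is $\hat\varphi A'$. In particular,*
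$$\operatorname{rad}A[2]=A[2]\cap2A,\qquad r(E)\le\dim\operatorname{rad}A[2].$$

*Proof.* Both $\varphi$ and $\hat\varphi$ are surjective on divisible parts. Hence $A[\varphi]$ surjects onto the kernel of $\varphi$ on $A/A_{\rm div}$, and $\hat\varphi A'\supseteq A_{\rm div}$. The first claim now follows from adjointness for the perfect pairings on the finite quotients. For the rest, take $\varphi=2$. ∎

Since $A/A_{\rm div}$ has a perfect alternating pairing, we also have $r(E)\equiv\dim A[2]\pmod 2$.

For $v\in\Sigma$, let $\mathcal L_v\subseteq H^1(K_v,V)$ be the Kummer image of $E^{\chi_v}(K_v)$. For $v\notin\Sigma$, let $\mathcal L_v$ be the group of unramified classes. Each $\mathcal L_v$ is its own annihilator under local Tate duality. Define the finite group
$$\mathcal S=\{a\in H^1(K,V): a_v\in\mathcal L_v\text{ for all }v\}.$$
For $\mathfrak p\in\mathcal P$, the groups $\mathrm{Sel}_2(E_{\mathfrak p})$ and $\mathcal S$ are defined by the same local conditions away from $\mathfrak p$.

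Let $g$ be a Frobenius element at $\mathfrak p$. The classes in $\mathcal S$ that are trivial at $\mathfrak p$ form the subspace
$$S_{\mathfrak p}=\{a\in\mathcal S: a(g)\in(g-1)V\}.$$
Evaluation at a generator of tame inertia gives a surjection $\rho:H^1(K_{\mathfrak p},V)\to V^g$ whose kernel is the group of unramified classes. We also apply $\rho$ to global classes. Put $A_{\mathfrak p}=\mathrm{Sel}_{2^\infty}(E_{\mathfrak p}/K)$, and let $\delta$ be the Kummer map of $E_{\mathfrak p}$.

**Lemma 2.3.** *Let $\mathfrak p\in\mathcal P$.*

1. *The kernel of $\rho$ on $\mathrm{Sel}_2(E_{\mathfrak p})$ is $S_{\mathfrak p}$. We have $\rho(\delta P)=P$ for $P\in V^G$, and $A_{\mathfrak p}[2]=\mathrm{Sel}_2(E_{\mathfrak p})/\delta(V^G)$.*
2. *The space $S_{\mathfrak p}$ embeds in $A_{\mathfrak p}[2]$ with codimension $\nu=\dim\big(\rho(\mathrm{Sel}_2(E_{\mathfrak p}))/V^G\big)$, and*
$$\nu+\dim(\mathcal S/S_{\mathfrak p})\le\dim(V^g/V^G). \tag{2.2}$$

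*Proof.* A generator $\tau$ of tame inertia at $\mathfrak p$ acts on $E_{\mathfrak p}[2^\infty]$ as $-1$. Hence $E_{\mathfrak p}(K_{\mathfrak p})[2^\infty]=V^g$ and $E_{\mathfrak p}(K)[2^\infty]=V^G$. The second equality gives the description of $A_{\mathfrak p}[2]$.

Since $\mathfrak p\nmid2$, the local Kummer image at $\mathfrak p$ is $\delta(V^g)$. If $2\tilde P=P\in V^g$, then $\tau\tilde P-\tilde P=P$, so $\rho(\delta P)=P$. Thus $\rho$ is injective on the local Kummer image. This proves (1) and the first assertion of (2).

Let $a\in\mathcal S$ and $\xi\in\mathrm{Sel}_2(E_{\mathfrak p})$. Their local pairing vanishes at every $v\ne\mathfrak p$, so by reciprocity it vanishes at $\mathfrak p$. Local duality pairs the unramified classes at $\mathfrak p$ perfectly with $V^g$. Therefore
$$\dim(\mathcal S/S_{\mathfrak p})+\dim\rho(\mathrm{Sel}_2(E_{\mathfrak p}))\le\dim V^g,$$
which is (2.2). ∎

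## 3. Variation of the Cassels–Tate pairing

### 3.1. The governing group

Let $a,b$ be cocycles whose classes lie in $\mathcal S$. The class of $a\cup b$ in $H^2(K,\mathbb F_2)=\mathrm{Br}(K)[2]$ is locally trivial, so it is trivial. Hence there is a continuous function $\gamma=\gamma_{a,b}:G\to\mathbb F_2$ with
$$\gamma(xy)=\gamma(x)+\gamma(y)+e\big(a(x),x\,b(y)\big). \tag{3.1}$$
If $a\cup b$ is identically zero, we take $\gamma=0$.

We may choose $\gamma$ to be unramified outside $\Sigma$. To see this, let $H$ be the open normal subgroup of elements that act trivially on $V$ and are killed by $a$ and $b$. It contains all inertia groups outside $\Sigma$. By (3.1), $\gamma|_H$ is a $G$-invariant character, and $\gamma$ factors through $G/\ker(\gamma|_H)$.

Suppose that $\gamma$ is nontrivial on inertia at some $\mathfrak q\notin\Sigma$. Since $\mathcal O_\Sigma$ has odd class number, some element of $K^\times$ has odd valuation at $\mathfrak q$ and is a unit at all other primes outside $\Sigma$. Adding its quadratic character to $\gamma$ preserves (3.1) and removes the ramification at $\mathfrak q$. Only finitely many such corrections are needed.

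There are finitely many cocycles with class in $\mathcal S$. Fix a finite Galois extension of $K$, unramified outside $\Sigma$ and containing $K_1$ and $K(V)$, through which all these cocycles and all the $\gamma_{a,b}$ factor. We use the following notation.

- $\Gamma$ is its Galois group.
- $N$ is the kernel of the action of $\Gamma$ on $V$.
- $\Gamma_1$ is the kernel of $\Gamma\to\mathrm{Gal}(K_1/K)$. It is the subgroup generated by squares.
- $\mathcal C\subseteq\Gamma$ is the preimage of $g_0$. It is a coset of $\Gamma_1$.

For $g\in\mathcal C$, put $S_g=\{a\in\mathcal S:a(g)\in(g-1)V\}$. For cocycles $a,b$ with classes in $S_g$, define
$$\theta_{a,b}(g)=\gamma_{a,b}(g)+e\big(P,b(g)\big),\qquad\text{where }a(g)=(g-1)P.$$
This is independent of $P$, because $V^g$ is orthogonal to $(g-1)V$.

**Proposition 3.1.** *Let $\mathfrak p\ne\mathfrak p'$ be primes in $\mathcal P$ whose Frobenius classes contain $g$ and $g'$. For $a,b$ with classes in $S_g\cap S_{g'}$, the Cassels–Tate pairings of $E_{\mathfrak p}$ and $E_{\mathfrak p'}$ satisfy*
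$$\langle a,b\rangle_{\mathfrak p}+\langle a,b\rangle_{\mathfrak p'}=\theta_{a,b}(g)+\theta_{a,b}(g').$$

*Proof.* We recall the Weil pairing definition of the Cassels–Tate pairing ([Mi, I.6.9], [PS, §12.2], [MS, §3]). Choose a cochain $\tilde a:G\to E_{\mathfrak p}[4]$ with $2\tilde a=a$, and a $2$-cochain $\epsilon$ with values in $\bar K^\times$ such that $d\epsilon=d\tilde a\cup b$. For each $v$, choose a cocycle $\beta_v$ with values in $E_{\mathfrak p}[4]$, with class in the local Kummer image, such that $2\beta_v=a_v$. Then
$$\langle a,b\rangle_{\mathfrak p}=\sum_v\mathrm{inv}_v\big((\tilde a_v-\beta_v)\cup b_v-\epsilon_v\big).$$

Put $\psi=\chi_{\mathfrak p}+\chi_{\mathfrak p'}$, and let $d'$ be the coboundary for the Galois action on $E_{\mathfrak p'}[4]$. Since $-m=m+2m$ on $4$-torsion, every cochain $h$ satisfies
$$d'h=dh+\psi\cup2h.$$
Hence $d'\tilde a\cup b=d\tilde a\cup b+\psi\cup a\cup b$. For $E_{\mathfrak p'}$ we may therefore use the same $\tilde a$ together with $\epsilon'=\epsilon+\psi\cup\gamma$. If $\beta'_v$ denotes the local choice for $E_{\mathfrak p'}$, we obtain
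$$\langle a,b\rangle_{\mathfrak p}+\langle a,b\rangle_{\mathfrak p'}=\sum_v\mathrm{inv}_v(D_v),\qquad D_v=(\beta_v-\beta'_v)\cup b_v+\psi_v\cup\gamma_v.$$

If $v\in\Sigma$, then $\psi_v=0$ and we may take $\beta'_v=\beta_v$. So $D_v=0$.

If $v\notin\Sigma\cup\{\mathfrak p,\mathfrak p'\}$, both twists have good reduction at $v$, and every cochain in $D_v$ factors through the unramified quotient of $G_{K_v}$. Since $H^2(\hat{\mathbb Z},\mathbb F_2)=0$, the invariant is zero.

For $v=\mathfrak p$, choose the place above $\mathfrak p$ so that its Frobenius is $g$. Then $a_v=dP$, with $P$ as above. Choose $\tilde P$ with $2\tilde P=P$, and take $\beta_v=d\tilde P$ and $\beta'_v=d'\tilde P$. Then
$$D_v=\psi_v\cup(P\cup b_v+\gamma_v).$$
The cochain in parentheses has coboundary $a_v\cup b_v+a_v\cup b_v=0$. It is therefore an unramified quadratic character, with value $\theta_{a,b}(g)$ at Frobenius. Since $\psi_v$ is ramified, $\mathrm{inv}_v(D_v)=\theta_{a,b}(g)$. The same computation applies at $\mathfrak p'$. ∎

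Taking $g=g'$ shows that the Cassels–Tate pairing on $S_{\mathfrak p}=S_g$ depends only on $g$. We denote it by $\omega_g$. By Chebotarev's theorem it is defined for every $g\in\mathcal C$, and the primes in $\mathcal P$ are equidistributed according to the uniform measure on $\mathcal C$.

### 3.2. The variable part and the constant part

For $\sigma\in N$, evaluation gives a linear map $\mathrm{ev}_\sigma:\mathcal S\to V$, $a\mapsto a(\sigma)$. It is additive in $\sigma$, and
$$a(\tau\sigma\tau^{-1})=\tau\,a(\sigma)\qquad(\tau\in\Gamma). \tag{3.2}$$

The maps $\mathrm{ev}_\sigma$ have zero common kernel. Indeed, a class killed by all of them comes from $H^1(\Gamma/N,V)$. This group vanishes, because a Sylow $2$-subgroup of $\Gamma/N\subseteq\mathrm{GL}_2(\mathbb F_2)$ has order at most $2$ and $V$ is free over its group algebra.

For a linear map $f$ into $V$, write $f^*e$ for the alternating form $(a,b)\mapsto e(fa,fb)$.

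**Lemma 3.2.** *For $g\in\mathcal C$ and $\sigma\in N$, we have $\sigma^2g\in\mathcal C$, $S_{\sigma^2g}=S_g$ and*
$$\omega_{\sigma^2g}=\omega_g+\mathrm{ev}_\sigma^*e.$$

*Proof.* The element $\sigma^2$ lies in $\Gamma_1\cap N$ and is killed by every cocycle with class in $\mathcal S$. This gives the first two claims, and shows that $\theta_{a,b}(\sigma^2g)=\theta_{a,b}(g)+\gamma_{a,b}(\sigma^2)$. By (3.1), $\gamma_{a,b}(\sigma^2)=e(a(\sigma),b(\sigma))$. Now apply Proposition 3.1. ∎

For a $G$-stable line $T\subset V$, let $\mathcal U_T\subseteq\mathcal S$ be the space of classes represented by $T$-valued cocycles. Since $G$ acts trivially on $V/T$, every coboundary is $T$-valued.

**Lemma 3.3.** *The space $U_T=\mathcal U_T\cap S_g$ and the restriction of $\omega_g$ to $U_T$ are independent of $g\in\mathcal C$.*

*Proof.* The action on $V$ factors through $\mathrm{Gal}(K_1/K)$. So does every $T$-valued cocycle with class in $\mathcal S$, since it is a quadratic character unramified outside $\Sigma$. Hence $U_T$ is independent of $g$. For $T$-valued cocycles $a,b$ we have $\gamma_{a,b}=0$, so $\theta_{a,b}(g)$ depends only on $g_0$. ∎

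## 4. Random alternating forms

This section is pure linear algebra. Let $S$ be an $\mathbb F_2$-space of dimension $s$. Let $\mathcal E\subseteq\mathrm{Hom}(S,V)$ be a subspace whose members have zero common kernel, and let $\mathcal A$ be the span of the forms $f^*e$ with $f\in\mathcal E$. For each of the three lines $T\subset V$, put
$$W_T=\{a\in S: f(a)\in T\text{ for all }f\in\mathcal E\}.$$
Distinct lines give subspaces with zero intersection.

**Proposition 4.1.** *Let $\omega_0$ be an alternating form on $S$ such that $2\,i(W_T)\le s+1$ for every line $T$. Let $m$ be the number of lines with $W_T\ne0$. If $\omega$ is chosen uniformly from $\omega_0+\mathcal A$, then its radical has dimension at most $1$ with probability at least $(13-m)/255$. If $m=0$, this probability is at least $1/3$.*

Every form in $\mathcal A$ vanishes on $W_T\times W_T$. So the restriction of $\omega$ to $W_T$ is fixed, and the hypothesis holds for every $\omega\in\omega_0+\mathcal A$. Call a subspace of $S$ *confined* if it lies in some $W_T$.

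**Lemma 4.2.** *If $R\subseteq S$ has dimension at least $2$ and $f^*e$ vanishes on $R$ for all $f\in\mathcal E$, then $R$ is confined.*

*Proof.* The maps $f|_R$ form a linear space of maps of rank at most one. If two maps of rank one have different kernels and different images, their sum has rank two.

The common kernel is zero and $\dim R\ge2$, so two of the nonzero maps $f|_R$ have different kernels. They must have the same image $T$. Any other nonzero $f|_R$ has a kernel different from one of these two kernels, so its image is also $T$. ∎

**Lemma 4.3.** *Under the hypothesis of Proposition 4.1, let $\omega\in\omega_0+\mathcal A$ have radical $R$ of dimension at least $2$. Choose $f\in\mathcal E$ uniformly, and let $R'$ be the radical of $\omega+f^*e$.*

1. *If $R$ is not confined, then $\dim R'=\dim R-2$ with probability at least $1/4$.*
2. *If $R$ is confined, then with probability at least $1/4$ the space $R'$ is not confined and $\dim R'=\dim R$.*

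*Proof.* Choose a basis $t,t'$ of $V$ and write $f=\lambda t+\mu t'$ with $\lambda,\mu\in S^*$. A vector $x$ lies in $R'$ if and only if
$$\omega(x,\cdot)=\lambda(x)\mu+\mu(x)\lambda. \tag{4.1}$$

(1) By Lemma 4.2, there are $a,b\in R$ for which the function $f\mapsto e(fa,fb)$ is nonzero on $\mathcal E$. A nonzero Boolean function of degree at most two is nonzero on at least a quarter of its domain.

For such $f$, the restrictions of $\lambda$ and $\mu$ to $R$ are independent. Restricting (4.1) to $R$ gives $\lambda(x)=\mu(x)=0$. Hence $R'=R\cap\ker f$, which has dimension $\dim R-2$.

(2) Suppose that $R\subseteq W=W_T$, and take $t\in T$. As $f$ varies, $\mu$ runs through the whole annihilator of $W$, which has dimension $s-\dim W$. The subspace
$$B=\{\omega(w,\cdot):w\in\operatorname{rad}W\}$$
of this annihilator is proper, because (2.1) gives
$$\dim B=2\,i(W)-\dim W-\dim R\le s-\dim W-1.$$
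So the condition $\mu\in B$ defines a proper subspace of $\mathcal E$. The condition $\lambda|_R=0$ also defines a proper subspace, since $\mu|_R=0$ and the common kernel is zero. Two proper subspaces cover at most three quarters of $\mathcal E$. Let $f$ lie outside both.

Since $\mu|_R=0$, we can write $\mu=\omega(y,\cdot)$. After adding an element of $R$ to $y$, we may assume that $\lambda(y)=1$. Also $\mu(y)=\omega(y,y)=0$, so $y\in R'$.

Conversely, if $x\in R'$, restricting (4.1) to $R$ gives $\mu(x)=0$. Then $x-\lambda(x)y\in R\cap\ker\lambda$. Therefore
$$R'=(R\cap\ker\lambda)\oplus\langle y\rangle,$$
and $\dim R'=\dim R$.

If $y$ were in $W$, it would be in $\operatorname{rad}W$, contradicting $\mu\notin B$. So $R'\not\subseteq W_T$. Since $R'$ contains a nonzero element of $W_T$, it lies in no other $W_{T'}$ either. ∎

*Proof of Proposition 4.1.* Let $R$ be the radical of $\omega$, and let $j\in\{0,1\}$ be the parity of $s$. Then $\dim R\equiv j\pmod2$, and $2\,i(W_T)-s\le j$ for every $T$.

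We first bound the mean of $\#R$. For $a\ne0$, put
$$a^\sharp=\{b\in S:e(fa,fb)=0\text{ for all }f\in\mathcal E\}.$$
The image of the map $\mathcal A\to S^*$, $\alpha\mapsto\alpha(a,\cdot)$, is the annihilator of $a^\sharp$. Hence
$$\Pr(a\in R)\le2^{\dim a^\sharp-s}.$$

By Lemma 4.2, $a^\sharp=\langle a\rangle$ if $a$ lies in no $W_T$, and $a^\sharp=W_T$ if $a\in W_T$. In the second case, $a$ can lie in $R$ only if it lies in the fixed space $\operatorname{rad}W_T$. Summing over $a$ and using (2.1), we get
$$\mathbb E(\#R)\le1+2+\sum_{W_T\ne0}2^{2i(W_T)-s}\le2^j(3+m). \tag{4.2}$$

Let $x=\Pr(\dim R=j)$. If $m=0$, then (4.2) gives $x+4(1-x)\le3$, so $x\ge1/3$.

In general, let $y$ be the probability that $\dim R=j+2$ and $R$ is not confined. Let $z$ be the probability that $\dim R=j+2$ and $R$ is confined. Adding $f^*e$ for an independent uniform $f$ preserves the distribution of $\omega$. So Lemma 4.3 gives $x\ge y/4$ and $y\ge z/4$, whence $y+z\le20x$. By (4.2),
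$$3+m\ge x+4(y+z)+16(1-x-y-z)\ge16-255x.$$
This is the required bound. ∎

## 5. Choosing a curve in the isogeny class

Curves that are $K$-isogenous to $E$ have the same bad places. So we may use the same $\Sigma$, $(\chi_v)$ and $\mathcal P$ for all of them, and $r(E_{\mathfrak p})$ does not depend on the choice of curve.

Call $E$ **centred** if
$$2\,i(U_T)\le\dim\mathcal S\qquad\text{for every $G$-stable line }T\subset V. \tag{5.1}$$
Here $U_T$ carries the constant form of Lemma 3.3.

**Lemma 5.1.** *Let $\varphi:E\to E'$ be a $2$-isogeny over $K$. Put $T=\ker\varphi$ and $T'=\ker\hat\varphi$, and use primes for objects attached to $E'$. Then*
$$2\,i(U_T)+2\,i(U'_{T'})\le\dim\mathcal S+\dim\mathcal S'.$$

*Proof.* Fix $\mathfrak p\in\mathcal P$, and put $A=A_{\mathfrak p}$ and $A'=A'_{\mathfrak p}$. By Lemma 2.2,
$$\operatorname{rad}A[\varphi]=A[\varphi]\cap\hat\varphi A'=\hat\varphi(A'[2]).$$
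Thus $2\,i(A[\varphi])=\dim A[\varphi]+\dim A'[2]-\dim A'[\hat\varphi]$. Adding the same formula for $\hat\varphi$ gives
$$2\,i(A[\varphi])+2\,i(A'[\hat\varphi])=\dim A[2]+\dim A'[2]. \tag{5.2}$$

Let $\nu,\nu'$ be the codimensions in Lemma 2.3. They are at most $1$, since both curves have a rational point of order $2$. We claim that
$$i(U_T)\le i(A[\varphi])-\nu'. \tag{5.3}$$
As $U_T\subseteq A[\varphi]$, this is clear if $\nu'=0$.

Suppose that $\nu'=1$. Then $(V')^G=T'$, and some $\xi\in\mathrm{Sel}_2(E'_{\mathfrak p})$ has $\rho(\xi)\notin T'$. The class $x=\hat\varphi\xi\in\mathrm{Sel}_2(E_{\mathfrak p})$ is $T$-valued, and $\rho(x)$ is the generator $t$ of $T$. Its image in $A$ lies in $\operatorname{rad}A[\varphi]$.

Suppose that this image lies in $U_T$. Then $x=u+\delta P$ with $u\in U_T$ and $P\in V^G$. Applying $\rho$ gives $P=t$, so $\delta t$ is $T$-valued. If $2\tilde t=t$, this says that $Q=\varphi(\tilde t)$ is a rational point of $E'_{\mathfrak p}$. But $2Q=0$ and $\hat\varphi Q=t\ne0$, which contradicts $(V')^G=T'$.

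So $\operatorname{rad}A[\varphi]$ contains an element outside $U_T$. This element can be adjoined to any isotropic subspace of $U_T$, which proves (5.3).

Combining (5.2), (5.3) and the analogue of (5.3) for $\hat\varphi$, we obtain
$$2\,i(U_T)+2\,i(U'_{T'})\le\dim S_{\mathfrak p}+\dim S'_{\mathfrak p}-\nu-\nu'\le\dim\mathcal S+\dim\mathcal S'. \qquad ∎$$

**Proposition 5.2.** *Every elliptic curve over $K$ is $K$-isogenous to a centred curve.*

*Proof.* Put $E_0=E$. If $E_k$ is not centred, choose a line $T_k$ that violates (5.1), and put $E_{k+1}=E_k/T_k$. By Lemma 5.1, the kernel of the dual isogeny satisfies (5.1) on $E_{k+1}$. So no step is the dual of the previous step, and all the composite isogenies have cyclic kernel. If the process stops, we are done.

Suppose that it does not stop. A $K$-isogeny class contains finitely many $K$-isomorphism classes [Si, IX.6.2]. So some $E_k$ has $K$-endomorphisms with cyclic kernels of arbitrarily large $2$-power order. Hence $\mathrm{End}_K(E_k)$ is an order in an imaginary quadratic field $F$.

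Moreover, $2$ splits in $F$. Otherwise $F\otimes\mathbb Q_2$ would be a field in which these endomorphisms tend to $0$. They would eventually be divisible by $2$ in $\mathrm{End}_K(E_k)$, which is incompatible with having cyclic kernel.

Replace $E$ by a $K$-isogenous curve with $\mathrm{End}_K(E)=\mathcal O_F$ [Ru, §5]. We show that this curve is centred. Write $2\mathcal O_F=\mathfrak q_1\mathfrak q_2$, so that $V=E[\mathfrak q_1]\oplus E[\mathfrak q_2]$. The local conditions are $\mathcal O_F$-modules, so they decompose as $\mathcal L_v=\mathcal L_{v,1}\oplus\mathcal L_{v,2}$. Correspondingly, $\mathcal S=\mathcal S_1\oplus\mathcal S_2$.

The Weil pairing makes these two Selmer structures dual to each other. The Greenberg–Wiles formula [NSW, 8.7.9] therefore gives
$$\frac{\#\mathcal S_1}{\#\mathcal S_2}=\prod_{v\in\Sigma}\frac{\#\mathcal L_{v,1}}{2}=\prod_{v\in\Sigma}\frac{\#(B_v/\mathfrak q_1B_v)}{\#B_v[\mathfrak q_1]},\qquad B_v=E^{\chi_v}(K_v).$$

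The action on the tangent space embeds $F$ in $K$. For finite $v$, the local factor is unchanged on passing to an $\mathcal O_F$-submodule of finite index, and the logarithm identifies one such submodule with $\mathcal O_v$. So the factor equals $\#(\mathcal O_v/\mathfrak q_1\mathcal O_v)$. The product of these factors is $2^{[K:F]}$. There are $[K:F]$ archimedean places, all complex, and each contributes $1/2$. Hence
$$\dim\mathcal S_1=\dim\mathcal S_2=\tfrac12\dim\mathcal S.$$

The Galois action on $V$ is trivial. So for every line $T$, the space $U_T$ meets $\mathcal S_1$ or $\mathcal S_2$ trivially. Thus $\dim U_T\le\frac12\dim\mathcal S$, which implies (5.1). ∎

## 6. Proof of Theorem A

By Proposition 5.2, we may assume that $E$ is centred. If $E(K)[2]=0$, this already holds, since there is no stable line.

For a line $T\subset V$ and $g\in\mathcal C$, put
$$\mathcal W_T=\{a\in\mathcal S:a(N)\subseteq T\},\qquad W_{T,g}=\mathcal W_T\cap S_g.$$
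For $a\neq0$, the subspace $a(N)$ is nonzero, and it is $G$-stable by (3.2). So $\mathcal W_T=0$ unless $T$ is stable.

Call $g\in\mathcal C$ **admissible** if

- **(A1)** $\dim(\mathcal S/S_g)=\dim(V^g/V^G)$, and
- **(A2)** $2\,i(W_{T,g})\le\dim S_g+1$ for every stable line $T$, with respect to $\omega_g$.

By (2.2), condition (A1) is automatic when $V^g=V^G$. When $\dim(V^g/V^G)=1$, it is equivalent to $S_g\ne\mathcal S$.

**Lemma 6.1.** *Let $m$ be the number of stable lines in $V$. Among the primes of $\mathcal P$ with admissible Frobenius, the proportion with $\dim\operatorname{rad}A_{\mathfrak p}[2]\le1$ is at least $(13-m)/255$. It is at least $1/3$ if $m=0$.*

*Proof.* By (A1) and (2.2), we have $A_{\mathfrak p}[2]=S_g$ for these primes. Let $Z$ be the group generated by the squares of elements of $N$. By Lemma 3.2, the space $S_g$ and the restrictions of $\omega_g$ to the spaces $W_{T,g}$ are constant on each coset $Zg$. So the admissible elements form a union of such cosets.

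Fix an admissible coset $Zg$, and take $S=S_g$ and $\mathcal E=\{\mathrm{ev}_\sigma|_S:\sigma\in N\}$ in §4. By Lemma 3.2, the map $z\mapsto\omega_{zg}-\omega_g$ is a surjective homomorphism $Z\to\mathcal A$. Hence $\omega_{zg}$ is uniformly distributed in $\omega_g+\mathcal A$. Now apply Proposition 4.1 and Chebotarev's theorem. ∎

By Lemma 2.2, the primes counted in Lemma 6.1 satisfy $r(E_{\mathfrak p})\le1$. It remains to find enough admissible elements. If $V^G\ne0$, all elements of $\mathcal C$ act in the same way on $V$, so the following three cases are exhaustive.

### Case 1: $V^G=0$

Condition (A2) is empty. The image of $\Gamma_1$ in $\mathrm{GL}_2(\mathbb F_2)\cong S_3$ is the subgroup of order $3$. If $\mathcal C$ maps onto this subgroup, then two thirds of its elements have $V^g=0$, and these are admissible.

Otherwise every $g\in\mathcal C$ acts as a transposition, and $\dim V^g=1$. If $\mathcal S=0$, then (2.2) gives $\dim A_{\mathfrak p}[2]\le1$ for every $\mathfrak p\in\mathcal P$, and we are done.

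If $\mathcal S\ne0$, fix a cocycle $a$ with nonzero class in $\mathcal S$. Then $a(N)=V$. Let $\tau\in\Gamma$ act with order $3$ on $V$. For $\sigma\in N$, we have
$$a(\tau\sigma\tau^{-1}\sigma^{-1})=(\tau-1)a(\sigma).$$
So $a$ maps $N\cap\Gamma_1$ onto $V$. Since $a(zg)=a(z)+a(g)$ for $z\in N$, half of the elements $g\in\mathcal C$ satisfy $a(g)\notin(g-1)V$. These are admissible.

Lemma 6.1 now gives a proportion of at least $\frac12\cdot\frac13=\frac16$.

### Case 2: $V^G\ne0$, and $V^g=V^G$ for $g\in\mathcal C$

Condition (A1) holds, with $S_g=\mathcal S$. The group $\Gamma$ is generated by $N$ and $g$.

Let $T$ be a stable line and let $a\in\mathcal W_T$. The reduction of $a$ modulo $T$ is a homomorphism $\Gamma\to V/T$ that kills $N$. It also kills $g$, because $a(g)\in(g-1)V\subseteq T$. So $a$ is $T$-valued, and $W_{T,g}=U_T$.

Thus (5.1) implies (A2), and every $g\in\mathcal C$ is admissible. Lemma 6.1 gives a proportion of at least $10/255>1/50$.

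### Case 3: $V^G=T$ is a line, and $\mathcal C\subseteq N$

Here $T=\langle t\rangle$ is the only stable line, and we drop it from the notation. Let $\kappa:\Gamma\to\mathbb F_2$ be the character with kernel $N$. For $a\in\mathcal S$, let $\bar a:\Gamma\to V/T=\mathbb F_2$ be its reduction. Then
$$\mathcal U=\{a\in\mathcal S:\bar a=0\},\qquad\mathcal W=\{a\in\mathcal S:\bar a\in\{0,\kappa\}\},$$
so $[\mathcal W:\mathcal U]\le2$. Also $S_g=\ker\mathrm{ev}_g$ has codimension at most $1$ in $\mathcal S$, by (2.2). By (5.1),
$$\text{$g$ is admissible whenever }S_g\ne\mathcal S\text{ and }i(W_g)\le i(U). \tag{6.1}$$

**Case 3a: $U=\mathcal S$.** By (5.1) and (2.1), the form on $U$ is nondegenerate. For every $\mathfrak p\in\mathcal P$, the space $U$ has codimension at most $1$ in $A_{\mathfrak p}[2]$. So $\dim\operatorname{rad}A_{\mathfrak p}[2]\le1$ for every $\mathfrak p$, and we are done.

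**Case 3b: $U=\mathcal U\ne\mathcal S$.** Choose $a\in\mathcal S\setminus\mathcal U$, taking $a\in\mathcal W$ if $\mathcal W\ne\mathcal U$. A group is not the union of two proper subgroups, so there is $\sigma\in\Gamma$ with $\kappa(\sigma)=\bar a(\sigma)=1$. Then
$$a(\sigma^2)=(1+\sigma)a(\sigma)=t,\qquad a(\sigma^2g)=t+a(g).$$
So at least half of the elements $g\in\mathcal C$ have $a(g)\ne0$. For these we have $S_g\ne\mathcal S$ and $W_g=U$, so they are admissible by (6.1).

**Case 3c: $U\ne\mathcal U$.** Now $S_g\ne\mathcal S$ for every $g\in\mathcal C$. If $\mathcal W=\mathcal U$, then $W_g=U$ and every $g$ is admissible. Otherwise $W_g=U\oplus\langle b\rangle$ for some $b$, depending on $g$, with $\bar b=\kappa$.

If $\operatorname{rad}U=0$, then $\dim\operatorname{rad}W_g\le1$. Hence $2\,i(W_g)\le\dim W_g+1\le\dim S_g+1$, and again every $g$ is admissible.

Suppose that $\operatorname{rad}U$ contains a nonzero class $a=\eta t$, where $\eta$ is a quadratic character. If $\omega_g(a,b)=1$, then $\operatorname{rad}W_g$ is a proper subspace of $\operatorname{rad}U$. In that case $i(W_g)\le i(U)$ by (2.1), so $g$ is admissible. We show that this happens for at least half of $\mathcal C$.

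Choose $\sigma\in\Gamma$ with $\kappa(\sigma)=1$. Since $a(N)\neq0$, we can choose $\tau\in N$ with $\eta(\tau)=1$. Put
$$z=\sigma\tau\sigma^{-1}\tau^{-1}\in N\cap\Gamma_1.$$
For every $c\in\mathcal W$ we have $c(z)=(\sigma-1)c(\tau)=0$. Hence $W_{zg}=W_g$.

For $\gamma=\gamma_{a,b}$, equation (3.1) reads
$$\gamma(xy)=\gamma(x)+\gamma(y)+\eta(x)\kappa(y).$$
Since $\sigma\tau=z\tau\sigma$ and $\eta(z)=0$, we obtain
$$\gamma(z)=\gamma(\sigma\tau)+\gamma(\tau\sigma)=\eta(\sigma)\kappa(\tau)+\eta(\tau)\kappa(\sigma)=1.$$
Proposition 3.1 gives $\omega_{zg}(a,b)=\omega_g(a,b)+1$. So at least one of $g$ and $zg$ is admissible. As $z$ does not depend on $g$, at least half of $\mathcal C$ is admissible.

In Cases 3b and 3c, Lemma 6.1 with $m=1$ gives a proportion of at least
$$\frac12\cdot\frac{12}{255}=\frac2{85}>\frac1{50}.$$
This completes the proof of Theorem A. ∎

## 7. Proofs of the corollaries

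*Proof of Corollary B.* For (2), let $\Sigma$ consist of $\infty$ and the primes dividing $M$, and let $\chi_v$ be the character of $\mathbb Q_v(\sqrt{\pm p_0})$. Then $\mathcal P$ is the set of primes in the statement, and $E_p=E^{\pm p}$. Theorem A applies.

For (1), partition the primes $p\nmid2N_E$ according to the square classes of $p^*$ at the places dividing $2N_E\infty$. By (2), at least $1/50$ of each part satisfies $r(E^{p^*})\le1$. Monsky's theorem [Mon] says that $(-1)^{r}$ equals the root number $w$ for every elliptic curve over $\mathbb Q$. Thus
$$(-1)^{r(E^{p^*})}=w(E^{p^*})=w(E)\left(\frac{-N_E}{p}\right).$$
The right side is constant on each part. It takes each sign for half of all primes, since $-N_E$ is not a square. This proves (1). Part (3) follows at once from the $2$-converse theorem. ∎

*Proof of Corollary C.* Replace $E$ by a twist with $r(E)$ even. Choose $\Sigma$, take all $\chi_v$ trivial, and replace $E$ by a centred isogenous curve. Then $\mathcal S=\mathrm{Sel}_2(E/K)$, so
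$$\dim\mathcal S\equiv\dim V^G\pmod2.$$
Also $\mathcal C=\Gamma_1$, so $\dim V^g$ is even for every $g\in\mathcal C$.

In particular, transpositions do not occur in Case 1. Case 3a does not occur either, since it forces $\dim\mathcal S$ to be even while $\dim V^G=1$. So §6 provides infinitely many primes with admissible Frobenius and $r(E_{\mathfrak p})\le1$. For these primes, (A1) shows that
$$\dim A_{\mathfrak p}[2]=\dim\mathcal S-\dim V^g+\dim V^G$$
is even. Hence $r(E_{\mathfrak p})=0$. ∎

*Proof of Corollary D.* Again $\mathcal S=\mathrm{Sel}_2(E/K)$ and $\mathcal C=\Gamma_1$. The primes inert in $L$ correspond to the elements $g$ with $V^g=0$. These form a union of admissible cosets of $Z$, and they satisfy $A_{\mathfrak p}[2]=\mathcal S$.

By the proof of Lemma 6.1, at least $1/3$ of these primes have $\dim(A_{\mathfrak p}[2]\cap2A_{\mathfrak p})=j$. Since $r(E_{\mathfrak p})\equiv s\pmod2$, we then have $r(E_{\mathfrak p})=j$, and the finite part of $A_{\mathfrak p}$ is killed by $2$. The last assertion follows from (1.1). ∎
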